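\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}[section]
\newtheorem{corollary}{Corollary}[section]
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb{R}}
\def\na{\nabla}
\def\de{\partial}
\def\vt{\vartheta}
\def\ep{\varepsilon}
\def\Hn{\mathbb{H}^n}
\def\cH{\mathcal{H}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cQ{\mathcal{Q}}
\def\cX{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A sharp Heintze--Karcher inequality in $\Hn$\\ for the horizontal curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\noindent\bf Abstract} {\small We determine the infimum of the total inverse horizontal mean curvature among mean convex domains of given volume in the Heisenberg group $\Hn$, $n\geq 2$, with no symmetry assumption and no restriction on the characteristic set. Up to left translations and dilations there is exactly one optimal domain. It is explicit, and it is the midpoint of a one-parameter family joining the Pansu ball to the gauge ball.}

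\section{Introduction}

Let $\Hn$ be $\R^{2n}\times\R$, with points $\xi=(z,t)$, $z=(x,y)$, endowed with the product and the dilations
$$
\xi\circ\xi'=\Big(z+z',\,t+t'+2\sum_{k=1}^n(x_ky_k'-y_kx_k')\Big),\qquad \delta_R(\xi)=(Rz,R^2t).
$$
For $1\leq q\leq 2$ consider the rotationally invariant domain
\begin{equation}\label{family}
\Omega_q=\Big\{(z,t)\,:\,|z|<1,\quad |t|<2\int_{|z|}^1\frac{r^{1+q}}{\sqrt{1-r^{2q}}}\,dr\Big\}.
\end{equation}
The two ends of this family are the usual substitutes for the Euclidean ball: $\Omega_2=\{|z|^4+t^2<1\}$ is the gauge ball, and $\Omega_1$ is the Pansu ball, whose boundary has constant horizontal mean curvature.

Recognizing such domains from the curvature of their boundary has proved difficult, especially for $n\geq2$. Ritor\'e and Rosales obtained an Alexandrov theorem in $\mathbb H^1$ \cite{RR2}, and one for rotationally invariant hypersurfaces in $\Hn$ \cite{RR1}. For $n\geq 2$, Pansu spheres were characterized among umbilic hypersurfaces in \cite{CCHY}, and Guidi, Martino and Tralli \cite{GMT} did the same for gauge spheres (see \cite{MT} for related overdetermined problems). More recently Chen, Kao and Lien classified the stable closed hypersurfaces of constant mean curvature \cite{CKL1} and presented a proof of Pansu's isoperimetric conjecture \cite{CKL2,CKL3}.

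In $\R^d$, a basic tool for treating embedded hypersurfaces with no symmetry, umbilicity or stability is the Heintze--Karcher inequality $\int_{\de\Omega}H^{-1}\geq\frac{d}{d-1}|\Omega|$, with equality only for balls \cite{HK,Ro}. Ros deduced it from Reilly's formula \cite{Re}. A Reilly formula in $\Hn$ was proved by Montefalcone \cite{Mf}, but commuting horizontal derivatives produces a term with no sign. Fogagnolo, Pinamonti and Verzellesi \cite{FPV} posed in $\mathbb H^1$ the problem of minimizing the Heintze--Karcher quotient. They found that the Pansu ball and the gauge ball have the same quotient, and that neither is a minimizer. We are not aware of any previous determination of the best constant for $n\geq2$.

\vskip 0.4cm

Here we solve this problem for every $n\geq 2$. The horizontal distribution $\cH$ is spanned by the left-invariant vector fields
$$
X_j=\de_{x_j}-2y_j\de_t,\qquad Y_j=\de_{y_j}+2x_j\de_t,\qquad j=1,\dots,n,
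$$
which are declared orthonormal. A point of $M=\de\Omega$ is characteristic if the tangent space there is $\cH$. At the other points $M$ has an outer horizontal unit normal $\nu$ and a horizontal mean curvature $H=\dv\nu$, which we do not divide by $2n-1$. We write $\sigma_H$ for the horizontal perimeter measure and $|\Omega|$ for the Lebesgue measure.

\begin{theorem}\label{main}
Fix $n\geq2$. Let $\Omega\subset\Hn$ be a bounded connected open set whose boundary $M$ is of class $C^{2,\varsigma}$ for some $\varsigma\in(0,1)$. If $H>0$ at every non-characteristic point, then
\begin{equation}\label{HK}
\int_M\frac{d\sigma_H}{H}\ \geq\ \frac{16\,n(n+1)}{(4n+1)^2}\,|\Omega|.
\end{equation}
\end{theorem}

\begin{theorem}\label{rigid}
Under the same assumptions, equality holds in \eqref{HK} if and only if $\Omega=\xi_0\circ\delta_R(\Omega_{3/2})$ for some $\xi_0\in\Hn$ and $R>0$.
\end{theorem}

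The boundary of $\Omega_{3/2}$ is of class $C^3$, and its curvature is $(2n+\frac12)\sqrt{|z|}$. The constant in \eqref{HK} is $1-(4n+1)^{-2}$ times the quotient $\frac{2n+2}{2n+1}$ of the Pansu ball. Because of this gap, as anticipated in \cite{FPV}, the inequality does not yield the Alexandrov theorem for $n\geq 2$, and we do not settle that problem. The proof uses $n\geq2$ in an essential way, and we make no claim about $\mathbb H^1$.

We follow the outline of Ros, but we replace the torsion problem with a quasilinear equation modelled on $\Omega_{3/2}$, whose coefficients depend also on the vertical derivative of the solution. To the Reilly vector field we add corrections tangent to the level sets. They do not change the flux through $M$, and they turn the divergence into a constant plus a positive definite quadratic form. Adapting the equation to the optimal shape has a precedent in the anisotropic setting of \cite{DMMN}, and correcting a divergence until it becomes a sum of squares is the method of Jerison and Lee \cite{JL}. Measuring the deviation from a rotational model through a normal angle, with the dilation speed of the model as a weight, was done on a single hypersurface in \cite{CKL1}.

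Section \ref{sec2} contains the divergence formulas we need and the description of the domains \eqref{family}. In Section \ref{sec3} we prove the pointwise identity (Lemmas \ref{identity} and \ref{positive}), then Theorem \ref{main} and Theorem \ref{rigid}. We end with Corollary \ref{cor}, on domains whose curvature is bounded from below.

\section{Definitions and preliminaries}\label{sec2}

Throughout the paper $n\geq2$ and
$$
N=2n,\qquad m=2n-2,\qquad \mu=N+\tfrac12 .
$$
Put $T=2\de_t$ and $X_{n+j}=Y_j$. Let $\la\cdot,\cdot\ra$ be the metric for which $X_1,\dots,X_N,T$ are orthonormal, and $\na$ the flat connection for which they are parallel. With $JX_j=Y_j$, $JY_j=-X_j$ ($j\leq n$) and $JT=0$, we have
\begin{equation}\label{bracket}
[V,V']=\na_VV'-\na_{V'}V+2\la JV,V'\ra T,
\end{equation}
and $\dv V=\tr\na V$ is the divergence for the Lebesgue measure. For a function $u$ we write
$$
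\na_Hu=\sum_{i=1}^N(X_iu)X_i,\qquad \rho=|\na_Hu|,\qquad\omega=Tu,\qquad Du=\na_Hu+\omega T .
$$
By \eqref{bracket},
\begin{equation}\label{hess}
\la\na_VDu,V'\ra-\la\na_{V'}Du,V\ra=2\omega\la JV,V'\ra .
\end{equation}
Where $\rho>0$ we set
$$
\nu=\na_Hu/\rho,\qquad\alpha=\omega/\rho,\qquad\eta=J\nu,\qquad\tau=T-\alpha\nu,\qquad\cH^0=\cH\cap\{\nu,\eta\}^\perp .
$$
The tangent space to a level set of $u$ is spanned by $\eta$, $\tau$ and the $m$-dimensional space $\cH^0$. We denote by $\na'f$ the projection of $\na_Hf$ on $\cH\cap\nu^\perp$, and by $J_0$ the projection on $\cH^0$ followed by $J$. From \eqref{hess} we get
\begin{equation}\label{basic}
\na_\nu\nu=\na'\log\rho+2\alpha\eta,\qquad\na_T\nu=\rho^{-1}\na'\omega,\qquad\dv(\rho\eta)=-N\omega,\qquad\dv(\rho\tau)=-\omega\dv\nu .
\end{equation}
In particular $\na_\tau\nu=\na'\alpha-2\alpha^2\eta$.

\begin{definition}[horizontal shape operator, see \cite{Ri,CCHY}]
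The symmetric endomorphism $A$ of $\cH\cap\nu^\perp$ is defined by $\na_V\nu=AV+\alpha J_0V$. Its trace is $H=\dv\nu$. We write $A\eta=l\eta+\beta$ with $\beta\in\cH^0$. We split the $\cH^0$-block of $A$ as $k\,{\rm Id}+A^++A^-$, where $A^+$ is traceless and commutes with $J$, and $A^-$ anticommutes with $J$. Thus $H=l+mk$.
\end{definition}

The next lemma trades derivatives along $\tau$ for horizontal ones. It comes from the brackets of $\cH^0$, which were computed for umbilic hypersurfaces in \cite[Lemma 2.2]{GMT}. Formula \eqref{codazzi} is a traced Codazzi equation (compare \cite{CCHY}). We identify $1$-forms and vector fields through the metric.

\begin{lemma}
Let $u$ be smooth with $\rho>0$, and let $V_1,\dots,V_m$ be an orthonormal frame of $\cH^0$. For every $1$-form $\Theta$,
\begin{equation}\label{trade}
\rho^{-1}\dv(\rho J_0\Theta)=\Theta(mk\eta-\beta-m\tau)-\tfrac12\sum_id\Theta(V_i,JV_i).
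\end{equation}
Moreover
\begin{equation}\label{codazzi}
\rho^{-1}\dv(\rho J\beta)=m(kl-k^2+\alpha^2-\eta\alpha)-|\beta|^2-|A^+|^2+|A^-|^2 .
\end{equation}
Finally, for any horizontal field $Y$ and any field $Z$,
\begin{equation}\label{bochner}
\dv\big(\na_ZY-(\dv Y)Z\big)=\tr(\na Y\,\na Z)-\dv Y\dv Z+2\la J\na_TY,Z\ra .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{basic} and $\na_\eta\eta=J\beta-l\nu$, the left-hand side of \eqref{trade} is $\sum_i\la\na_{V_i}J_0\Theta,V_i\ra-\Theta(\beta)$. The bracket $[V_i,JV_i]$ is tangent to the level set. By \eqref{bracket} it equals
$$
2\tau-\big(\la AV_i,V_i\ra+\la AJV_i,JV_i\ra\big)\eta
$$
plus the $\cH^0$-component of $\na_{V_i}JV_i-\na_{JV_i}V_i$. Hence
$$
\tfrac12\sum_id\Theta(V_i,JV_i)=-\sum_i\la\na_{V_i}J_0\Theta,V_i\ra-\Theta(m\tau-mk\eta),
$$
and \eqref{trade} follows. Now take $\Theta(V)=\la\na_V\nu,\eta\ra$. Then $J_0\Theta=J\beta$, $\Theta(\eta)=l$, $\Theta(\tau)=\eta\alpha-2\alpha^2$, and $d\Theta(V,V')=2\la J\na_V\nu,\na_{V'}\nu\ra$ because $\na$ is flat. Therefore $\frac12\sum_id\Theta(V_i,JV_i)=mk^2+m\alpha^2+|A^+|^2-|A^-|^2$, which gives \eqref{codazzi}. Formula \eqref{bochner} follows by expanding in the left-invariant frame and commuting two derivatives.
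\end{proof}

If $u$ is a defining function of a bounded $C^2$ domain $\Omega=\{u<0\}$, then $\nu,\alpha,\tau,A$ on $M=\de\Omega$ do not depend on $u$, and the characteristic set is $S_M=M\cap\{\rho=0\}$. The measure $\sigma_H$ is the Euclidean surface measure multiplied by $\rho$ and divided by the length of the Euclidean gradient of $u$. The outward flux of a field $V$ through $M\smallsetminus S_M$ is thus $\int_M\rho^{-1}Vu\,d\sigma_H$. The integrability in the next lemma is known, and is used also in \cite{CKL1}.

\begin{lemma}\label{char}
The set $S_M$ has zero surface measure, and
\begin{equation}\label{alphaint}
\int_M(1+\alpha^2)\,d\sigma_H<\infty,\qquad|H|\leq C(1+|\alpha|),\qquad|\tau\alpha|\leq C(1+|\alpha|)^3 .
\end{equation}
If $f\in C^1(M\smallsetminus S_M)$ is bounded and $\tau f$ is $\sigma_H$-integrable, then $\int_M\tau f\,d\sigma_H=\int_M\alpha Hf\,d\sigma_H$.
\end{lemma}
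\begin{proof}
The pointwise bounds hold because $\rho^{-1}\leq C(1+|\alpha|)$. Near a point of $S_M$ we can take $\pm u=t-w(z)$, so that $\rho=|2Jz-\na w|$ and $\alpha^2d\sigma_H=4\rho^{-1}dz$. The form $\la J\cdot,\cdot\ra$ vanishes on the kernel of $2J-\na^2w$, so this matrix has rank at least $n\geq2$. Hence two components of $2Jz-\na w$ belong to a $C^1$ system of coordinates. It follows that $\{\rho=0\}$ is negligible and that $\rho^{-1}$ is integrable.

If $f$ has compact support in $M\smallsetminus S_M$, the last statement follows from \eqref{basic} and the coarea formula. In general we multiply $f$ by a cut-off function of $\alpha/i$. The error is at most $C\int_{\{|\alpha|\geq i\}}\alpha^2d\sigma_H$, which tends to $0$ as $i\to\infty$.
\end{proof}

From now on $\vt\in(-\frac\pi2,\frac\pi2)$, a prime on a function of $\vt$ denotes its derivative, and
$$
c=\cos\vt,\qquad s=\sin\vt,\qquad a=\tan\vt .
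$$

\begin{example}\label{model}
Outside the $t$-axis define $L>0$ and $\vt$ by
$$
r=|z|=Lc^{1/q},\qquad t=\frac2qL^2\int_0^\vt\cos^{2/q}.
$$
The function $L$ is homogeneous of degree one, it extends continuously to $\Hn$, and $\Omega_q=\{L<1\}$. Along its level sets $dt=-2r\,dr/a$. With $\xi^H=\sum_j(x_jX_j+y_jY_j)$ and $R=r/c$, this gives
$$
\nu=\frac{c\,\xi^H+sJ\xi^H}{r},\qquad\alpha=\frac aR,\qquad\eta r=-s,\qquad\eta\vt=R\,\tau\vt=\frac qR .
$$
Since $r$ and $t$ are constant along $\cH^0$, we find $A=R^{-1}({\rm Id}+q\,\eta\otimes\eta)$ and $H=(N-1+q)/R$. On $\de\Omega_q$, after integration over the rotations, $d\sigma_H$ is a constant multiple of $r^NR\,d\vt$. Also $N|\Omega_q|=\int\la\xi^H,\nu\ra\,d\sigma_H=\int rc\,d\sigma_H$. Hence
\begin{equation}\label{quotient}
\frac1{|\Omega_q|}\int_{\de\Omega_q}\frac{d\sigma_H}H=\frac N{N-1+q}\,\frac{\int c^{\frac{N+2}q-2}\,d\vt}{\int c^{\frac{N+2}q}\,d\vt}=\frac{N(N+2)}{(N-1+q)(N+2-q)} .
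\end{equation}
For $q=\frac32$ this is $N(N+2)/\mu^2$, the constant in \eqref{HK}.

Now fix $q=\frac32$ and put
$$
U=\tfrac13L^3,\qquad I=\frac43\int_0^\vt\cos^{4/3},\qquad\Lambda=c^{7/3}+sI .
$$
Note that $\Lambda'=c(I-sc^{1/3})$ has the sign of $s$. For $u=U$, Euler's relation $rc\rho+t\omega=L^3$ yields
\begin{equation}\label{gradmap}
\rho=\frac{L^2c^{2/3}}\Lambda,\qquad\omega=\frac{Ls}\Lambda .
\end{equation}
Differentiating,
\begin{equation}\label{jac}
c\,d\log\rho=2c\,d\log L-\Big(\frac{2s}3+\frac{c\Lambda'}\Lambda\Big)d\vt,\qquad\frac\Lambda L\,d\omega=s\,d\log L+\frac{c^{4/3}}\Lambda\,d\vt .
\end{equation}
The matrix of this system is continuous, with positive determinant, on the closed interval $[-\frac\pi2,\frac\pi2]$. So $\omega/\sqrt\rho$ is a function of $\vt$ with nonzero derivative, and its range is $\R$. Therefore \eqref{gradmap} is a diffeomorphism onto the half-plane $\{\rho>0\}$. Consequently $DU$, read in the left-invariant frame, is a diffeomorphism from $\{z\neq0\}$ onto the set of vectors with nonzero horizontal part.
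\end{example}

\section{Reilly-type results}\label{sec3}

\subsection{The pointwise identity}

Let $u$ be any smooth function with $\rho>0$. We \emph{define} $L$ and $\vt$ as functions of $(\rho,\omega)$ by \eqref{gradmap}. In other words, they are the coordinates of the point at which $U$ has the same gradient as $u$. We put
$$
R=Lc^{-1/3},\qquad\varphi=\Lambda c^{-4/3},\qquad\phi=\rho^{-1},\qquad\text{so that}\qquad\alpha=\frac aR,\qquad\phi=\frac\varphi{R^2}.
$$
For $f=f(L,\vt)$ let $\dot f=\frac3{2R}\de_\vt f$, which is the value of $\eta f$ when $u=U$. For instance $\dot R=\frac12\alpha R$ and $\dot\alpha=\alpha^2+\frac32R^{-2}$. The following quantities vanish when $u=U$:
$$
P=\na'\log L,\qquad Q=\na'\vt-\frac3{2R}\eta,\qquad\mathring A=A-\frac1R\Big({\rm Id}+\frac32\eta\otimes\eta\Big),
$$
$$
\kappa=k-\frac1R,\qquad\ell=l-\frac5{2R},\qquad h=H-\frac\mu R=\ell+m\kappa .
$$
Our coefficients are
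\begin{gather*}
W=c^{2/3},\qquad G=\frac{\varphi-W}a,\qquad j=RG,\qquad B=\rho j,\qquad\gamma=3W+\alpha j-\dot{j},\\
e_0=2R^3(\alpha\phi-\dot\phi),\qquad e=e_0+(\tfrac52-N)G,\qquad E=\frac{(N-1)G-e_0-aW}R,\qquad\Theta=de-j\,d\Big(\frac\mu R\Big).
\end{gather*}
We first compute them. We have $e_0=4a\varphi-3\varphi'=3(s-c^{-1/3}I)$, whence
\begin{equation}\label{e0}
e_0'=-\varphi,\qquad ae_0=3(c^{-1}-\varphi).
\end{equation}
Differentiation shows that
$$
c^{1/3}G=I+\frac{c^{7/3}-c^2}s=\int_0^\vt p\cos,\qquad\text{where}\quad p=1+\frac{1-c^{1/3}}{s^2}=1+\frac1S,\quad S=\sum_{i=0}^5c^{i/3}.
$$
In particular $G$ is smooth, and $y=c^{1/3}G/s$ is an average of $p$ which does not exceed $I/s\leq\frac43$. Using $\varphi=W+aG$ and \eqref{e0} we obtain
\begin{equation}\label{coeff}
G=ayW,\qquad G'=pW+\tfrac13aG,\qquad\gamma=gW,\qquad\Theta=W\big(\mu ay\,d\log L-m\tilde p\,d\vt\big),
\end{equation}
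where $g=\frac32(2-p)$ and $\tilde p=p+\frac{2-p}{2m}$. Since $6c^2\leq S\leq6$, $S>1$ and $|S'|\leq\frac53|a|(S-1)\leq\frac5{12}|a|S^2$, we have
\begin{equation}\label{ranges}
\tfrac76\leq p<2,\qquad p\leq\tfrac76+\tfrac16a^2,\qquad\tfrac76\leq y\leq\tfrac43,\qquad0<g\leq\tfrac54,\qquad|\gamma'|\leq\tfrac32|a|W .
\end{equation}

Let $K>0$ be a constant, to be fixed in Lemma \ref{positive}. Our operator is
$$
\cL u=\dv Z+K\rho WH-F,
$$
where
$$
Z=W\na_Hu+BT=R^2\nu+B\tau,\qquad F=\frac\rho R\Big(\frac3c+(\mu+2+K\mu)W-\gamma\Big).
$$
We have $\cL U=0$. Indeed $\dv Z=\nu(R^2)+\rho\,\tau j+\rho WH$ by \eqref{basic}. When $u=U$ we have $R^2=3U/r$, so that $\nu(R^2)=\frac\rho R(\frac3c-\varphi)$, while $\tau j=\dot{j}/R=(2W+\varphi-\gamma)/R$ and $H=\mu/R$.

Our vector field is
$$
\cX=\na_Z\nu-hZ+\mu R\,\nu-\rho e\,\tau-\rho(E+2\alpha W)\,\eta-\frac\rho m\big(\gamma J\beta+J_0\Theta\big).
$$
Only the second and third terms are transversal to the level sets, and
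\begin{equation}\label{flux}
\rho^{-1}\cX u=2\mu R-R^2H,\qquad\text{which is at most }\mu^2/H\text{ when }H>0 .
\end{equation}

\begin{lemma}\label{identity}
For every smooth $u$ with $\rho>0$,
$$
\dv\cX=N(N+2)+\cD-h\,\cL u,\qquad\cD=\rho W(\cQ+Kh^2),
$$
where
\begin{align*}
\cQ={}&(4+3ya^2)|P|^2+(4-3p-y)a\la P,Q\ra+(p+\tfrac89a^2)|Q|^2\\
&+\frac\mu m(p+\tfrac13ya^2)\la J_0Q,P\ra+\Big\la\frac\mu mayP-\tilde pQ,\ \beta-m\kappa\eta\Big\ra-\frac{\gamma'}{mW}\la Q,J\beta\ra\\
&+\Big(1+\frac gm\Big)|A^+|^2+\Big(1-\frac gm\Big)|A^-|^2+\Big(2+\frac gm\Big)|\beta|^2+\ell^2+(m+g)\kappa^2-g\kappa\ell .
\end{align*}
\end{lemma}
\begin{proof}
\noindent{\it Step I.} We apply \eqref{bochner} with $Y=\nu$. By \eqref{basic},
\begin{align*}
\tr(\na\nu\,\na Z)&=\rho W(|A|^2-m\alpha^2)+2\alpha\,\eta(\rho W)+\rho\,\mathcal B,\qquad2\la J\na_T\nu,Z\ra=-2W\eta\omega,\\
\mathcal B&:=\rho^{-2}\big(\la\na'(\rho W),\na'\rho\ra+\la\na'B,\na'\omega\ra\big)=\la\na'j,\na'\alpha\ra-\la\na'R^2,\na'\phi\ra .
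\end{align*}
The last equality uses $R^2=\rho W+\alpha B$. Hence
$$
\dv\big(\na_Z\nu-HZ-2\rho\alpha W\eta\big)=-H\dv Z+\rho\,\mathcal B+\rho W\big(|A|^2-4\eta\alpha+(N+2)\alpha^2\big).
$$
Furthermore
$$
\dv\Big(\frac\mu RZ+\mu R\nu-\rho e\tau\Big)=\frac\mu R\dv Z+(\mu R+\omega e)H-\rho\,\Theta(\tau).
$$
The term $\Theta(\tau)$ is cancelled by \eqref{trade}. We obtain
\begin{equation}\label{stepone}
\dv\cX=h\,(\mu R+\omega e-\dv Z)+\rho\,\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal R={}&\mu^2\phi+\mathcal B+W\big(|A|^2-4\eta\alpha+(N+2)\alpha^2\big)-\eta E+N\alpha E+\frac{\mu\alpha e}R\\
&-\Theta\Big(k\eta-\frac\beta m\Big)+\frac1{2m}\sum_id\Theta(V_i,JV_i)-\frac1{m\rho}\dv(\rho\gamma J\beta).
\end{align*}
For $f=f(L,\vt)$ we have $\na'f=\dot f\eta+L\de_Lf\,P+\de_\vt f\,Q$. By \eqref{codazzi}, $\mathcal R$ is therefore a polynomial of degree two in $(\mathring A,P,Q)$. We compute its homogeneous parts. We shall use the following identity, which is immediate from the definitions:
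\begin{equation}\label{thetaE}
R^{-1}\Theta+dE=R^{-2}\big(e_0\,dR+\tfrac32\,dj\big)-d(\alpha W).
\end{equation}

\noindent{\it Step II: the constant term.} The right-hand side of \eqref{codazzi} has no constant term. Put $\dot\Theta=\frac3{2R}\Theta(\de_\vt)$. Using $R^2\phi=W+\alpha j$ and \eqref{thetaE}, the contributions besides $\mu^2\phi$ are
\begin{align*}
\dot{j}\dot\alpha-\alpha R^2\dot\phi&=\tfrac32R^{-2}(\dot{j}-\alpha j)-\alpha\dot W+\alpha^2W,\\
W\big((m+\tfrac{25}4)R^{-2}-4\dot\alpha+(N+2)\alpha^2\big)&=(m+\tfrac14)R^{-2}W+m\alpha^2W,\\
-\dot E-R^{-1}\dot\Theta&=-\tfrac12R^{-1}\alpha e_0-\tfrac32R^{-2}\dot{j}+\dot\alpha W+\alpha\dot W,\\
N\alpha E+\mu R^{-1}\alpha e&=\tfrac12R^{-1}\alpha e_0-N\alpha^2W+(N+\tfrac54)R^{-2}\alpha j .
\end{align*}
Their sum is $(N-\frac14)\phi$. So the constant term of $\rho\mathcal R$ is $\mu^2+N-\frac14=N(N+2)$.

\noindent{\it Step III: the linear terms.} The part linear in $(P,Q)$ is the value, at $d\log L=\la P,\eta\ra$ and $d\vt=\la Q,\eta\ra$, of the form
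$$
\dot{j}\,d\alpha+\dot\alpha\,dj-\alpha R^2d\phi-2R\dot\phi\,dR+(\gamma-4W)\,d\alpha-dE-R^{-1}\Theta .
$$
By \eqref{thetaE} and the definitions of $\gamma$ and $e_0$, this form equals $\alpha\,d(W+\alpha j-R^2\phi)=0$. The part linear in $\mathring A$ is
$$
\frac1R\Big(W(5\ell+2m\kappa)-\gamma(\ell+\tfrac12\kappa)+\tfrac32m\tilde pW\kappa\Big)=\frac{5W-\gamma}R\,h,
$$
because $\frac32m\tilde p=3m-(m-\frac12)g$. On the other hand \eqref{e0} gives
\begin{equation}\label{Fformula}
\mu R+\omega e=\frac\rho R\Big(\frac3c+(\mu-3)W\Big)=F-\frac\rho R\big((5+K\mu)W-\gamma\big).
\end{equation}
Thus the linear part of $\rho\mathcal R$ and the first term on the right of \eqref{stepone} add up to $K\rho Wh^2-h\cL u$.

\noindent{\it Step IV: the quadratic terms.} Write $\varrho=d\log R=d\log L+\frac a3d\vt$. By \eqref{coeff}, the symmetric form which defines $\mathcal B$ is
\begin{align}
dj\,d\alpha-dR^2d\phi&=(G\varrho+G'd\vt)\big((1+a^2)d\vt-a\varrho\big)+2\varrho\,(2\varphi\varrho-\varphi'd\vt)\notag\\
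&=W\Big((4+3ya^2)(d\log L)^2+(4-3p-y)a\,d\log L\,d\vt+(p+\tfrac89a^2)\,d\vt^2\Big).\label{Bform}
\end{align}
This is the first line of $W\cQ$. The three terms in the second line come respectively from $d\Theta=\mu G'\,d\vt\wedge d\log L$, from $-\Theta(k\eta-\beta/m)$, and from $-\frac1m\la\na'\gamma,J\beta\ra$. The third line comes from $W|\mathring A|^2$ and \eqref{codazzi}.
\end{proof}

\begin{lemma}\label{positive}
There are constants $K$ and $C$, depending only on $n$, such that
$$
\cQ+Kh^2\geq C^{-1}\Big(|\mathring A|^2+(1+a^2)\big(|P|^2+|Q|^2\big)\Big).
$$
\end{lemma}
\begin{proof}
Suppose first that $h=0$. Then $\ell=-m\kappa$, and the last three terms of $\cQ$ add up to at least $(1+\frac1m)\ell^2$. From $m\geq2$ and \eqref{ranges},
$$
\frac\mu m=1+\frac5{2m}\leq\frac94,\qquad\frac gm\leq\frac58,\qquad\tilde p^{\,2}\leq\Big(\frac12+\frac34p\Big)^2<2p,\qquad0<3p+y-4\leq3p-\frac83\leq\frac{10}3 .
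$$
Write $P=P_0+P_1\eta$ and $Q=Q_0+Q_1\eta$ with $P_0,Q_0\in\cH^0$. Young's inequality gives
\begin{align*}
\tfrac\mu m|a|y|P_0||\beta|&\leq|\beta|^2+\tfrac{27}{16}ya^2|P_0|^2,&\big|\big\la Q_0,\tilde p\beta+\tfrac{\gamma'}{mW}J\beta\big\ra\big|&\leq|\beta|^2+\big(\tfrac p2+\tfrac9{64}a^2\big)|Q_0|^2,\\
\tfrac\mu m|a|y|P_1\ell|&\leq\tfrac{4\mu}{9m}\ell^2+\tfrac{27}{16}ya^2P_1^2,&\tilde p\,|Q_1\ell|&\leq\tfrac12\ell^2+\tfrac12\tilde p^{\,2}Q_1^2 .
\end{align*}
Since $\frac{4\mu}{9m}+\frac12\leq1+\frac1m$ and $\frac{21}{16}y\geq\frac32$, we get $\cQ\geq\cQ_0+\cQ_1$, with
\begin{align*}
\cQ_0&=(4+\tfrac32a^2)|P_0|^2-\Big(\tfrac{81}{16}(p+\tfrac49a^2)^2+(3p-\tfrac83)^2a^2\Big)^{1/2}|P_0||Q_0|+(\tfrac p2+\tfrac23a^2)|Q_0|^2,\\
\cQ_1&=(4+\tfrac32a^2)P_1^2-\tfrac{10}3|aP_1Q_1|+(p-\tfrac12\tilde p^{\,2}+\tfrac89a^2)Q_1^2 .
\end{align*}
The form $\cQ_1$ is positive definite, because $\tilde p^{\,2}<2p$ and $\frac{100}9<16\cdot\frac89$. Four times the determinant of $\cQ_0$ equals
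$$
p\big(8-\tfrac{81}{16}p\big)+\Big(\tfrac{32}3-\tfrac32p-(3p-\tfrac83)^2\Big)a^2+3a^4 .
$$
If $a^2\leq2$, then $p\leq\frac32$ and all three coefficients are positive. If $a^2\geq2$, the bound $p<2$ shows that this expression is at least $3a^4-\frac{31}9a^2-\frac{17}4>0$.

After division by $1+a^2$, both forms have positive definite limits as $\vt\to\pm\frac\pi2$. Hence $\cQ\geq C^{-1}(1+a^2)(|P|^2+|Q|^2)$. Directly from the expression of $\cQ$ we also have $\cQ\geq C^{-1}|\mathring A|^2-C(1+a^2)(|P|^2+|Q|^2)$. A convex combination of these two bounds settles the case $h=0$.

In general, replacing $\ell$ with $-m\kappa$ changes $\cQ$ by at most $C|h|(|h|+|\kappa|)$. This is absorbed by taking $K$ large.
\end{proof}

We fix such a $K$. We write $f\asymp f'$ when $f/f'$ is bounded above and below by positive constants. We regard $L,\vt,F,Z$ as functions of the vector $Du\in\R^{N+1}$, and we measure an increment $v=v_H+v_TT$ of that vector by
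$$
\|v\|^2=W|v_H|^2+L^2v_T^2 .
$$

\begin{lemma}\label{structure}
We have $L\asymp\sqrt\rho+|\omega|$, $W\asymp\rho/L^2$, $0<F\leq CL$, $|B|\leq CL^3$, and
$$
|dL(v)|+|dF(v)|\leq\frac CL\|v\|,\qquad\la dZ(v),v\ra\geq C^{-1}\|v\|^2,\qquad|\la dZ(v),v'\ra|\leq C\|v\|\|v'\| .
$$
\end{lemma}
\begin{proof}
The first two relations follow from \eqref{gradmap}. Also $\rho^2W(1+a^2)\asymp L^4$, and \eqref{jac} gives
\begin{equation}\label{metric}
L^4\big((d\log L)^2+d\vt^2\big)\asymp W\,d\rho^2+L^2d\omega^2 .
\end{equation}
The functions $F/L=\Lambda^{-1}\big(3+cW(\mu+2+K\mu-g)\big)$ and $B/L^3=c^{1/3}G/\Lambda$ depend only on $\vt$, and they are bounded together with their derivatives. This gives the bounds on $F$, $B$, $dL$ and $dF$, as well as $|dB(v)|\leq CL\|v\|$. Similarly $|d(\rho W)(v)|\leq C\sqrt W\|v\|$. If $v^\perp$ is the component of $v_H$ orthogonal to $\nu$, then
$$
dZ(v)=Wv^\perp+d(\rho W)(v)\,\nu+dB(v)\,T,
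$$
and the last bound follows. Finally $d(\rho W)\,d\rho+dB\,d\omega$ is $\rho^2$ times the form \eqref{Bform}. By Lemma \ref{positive}, with $\mathring A=0$ and $P,Q$ parallel to $\eta$, it dominates a multiple of \eqref{metric}.
\end{proof}

\subsection{The inequality}

If $\cL u=0$ had a smooth negative solution in $\Omega$ vanishing on $M$, and if we could ignore the set $\{\rho=0\}$, then \eqref{HK} would follow from \eqref{flux} and Lemmas \ref{identity} and \ref{positive}. To deal with that set we regularize the equation. From now on $\Omega$ is as in Theorem \ref{main}, and $C$ depends only on $n$ and $\Omega$.

For $0<\ep\leq1$ put $\rho_\ep=\sqrt{\rho^2+\ep^2}$ and $\nu_\ep=\na_Hu/\rho_\ep$. A subscript $\ep$ on $L,W,B,F,\|\cdot\|$ means evaluation at $(\rho_\ep,\omega)$. Let $Z_\ep=W_\ep\na_Hu+B_\ep T$ and
$$
\cL_\ep u=\dv Z_\ep+K\rho_\ep W_\ep\dv\nu_\ep-F_\ep,\qquad\cE_\ep=\frac1{\rho_\ep}\sum_{i=1}^N\|\na_{X_i}Du\|_\ep^2 .
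$$
We write $\cE$ for the last quantity when $\ep=0$. The regularization amounts to appending a constant component $\ep$ to $\na_Hu$. So Lemma \ref{structure} holds for the regularized quantities, with the same constants.

\begin{lemma}\label{exist}
For $\ep,b\in(0,1]$ there is $u\in C^{2,\varsigma}(\overline\Omega)\cap C^\infty(\Omega)$ with $\cL_\ep u=b$ in $\Omega$ and $u=0$ on $M$. It is a defining function of $\Omega$, and
\begin{equation}\label{vertical}
|Du|\leq C,\qquad L_\ep^2|T\omega|\leq C\big(\sqrt{\rho_\ep\cE_\ep}+L_\ep+b\big).
\end{equation}
\end{lemma}
\begin{proof}
In the left-invariant frame, the principal coefficients form the matrix $\mathfrak a=dZ_\ep+KW_\ep({\rm Id}_{\cH}-\nu_\ep\otimes\nu_\ep)$. It is smooth in $Du$, and $\la\mathfrak av,v\ra\asymp\|v\|_\ep^2$. Its horizontal block is symmetric, so commutators produce no first-order terms. In Euclidean coordinates the equation is therefore an elliptic equation $a^{ik}(\xi,\de u)\,\de_{ik}u=F_\ep+b$.

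By the Leray--Schauder method \cite[Theorem 13.8]{GT}, it has a solution as soon as the solutions of $a^{ik}\de_{ik}u=\theta(F_\ep+b)$, $0\leq\theta\leq1$, which vanish on $M$ are bounded in $C^1$. We prove such a bound independently of $\ep$ and $b$.

We have $u\leq0$ by the maximum principle. Let $w=C_0e^{x_1}$ with $C_0$ large. For this function $\omega=0$ and $W_\ep=1$, so $a^{ik}(\xi,\de w)\de_{ik}w\geq w/C>C\sqrt w+1\geq F_\ep+b$. Hence $u-w$ has no interior minimum, and $|u|\leq C$.

For $|Du|\geq1$ we have $\|Du\|_\ep^2\asymp L_\ep^4$, while $|Du|+\tr\mathfrak a\leq CL_\ep^2$. Thus
$$
|Du|\tr\mathfrak a+F_\ep+b\leq C\la\mathfrak a\,Du,Du\ra\qquad\text{for }|Du|\geq1 .
$$
Under this structure condition, bounded solutions with zero boundary values on a domain with uniform exterior spheres satisfy a boundary gradient estimate \cite[Theorem 14.1]{GT}. So $|Du|\leq C$ on $M$.

Right-invariant vector fields commute with left-invariant ones. Each right-invariant derivative of $u$ therefore solves a linear homogeneous elliptic equation with no zero-order term, and the maximum principle gives $|Du|\leq C$ in $\Omega$.

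This proves existence. The strong maximum principle and Hopf's lemma show that $u$ is a defining function. The second bound in \eqref{vertical} follows by solving the equation for $T\omega$ and using Lemma \ref{structure}.
\end{proof}

In the rest of the paper we work with these solutions. Let $\psi\in C^1([0,\infty))$ be nondecreasing, and let $\ep'\in\{0,\ep\}$. We claim that
\begin{equation}\label{bdry}
\Big|\int_MB_{\ep'}\,\tau(\psi(\rho))\,d\sigma_H\Big|\leq C\,\Pi,\qquad\Pi=\sup_{M\smallsetminus S_M}\int_0^\rho L_{\ep'}(r,\alpha r)^2\,\psi'(r)\,dr .
\end{equation}
Indeed, put $f(\rho,\alpha)=\int_0^\rho B_{\ep'}(r,\alpha r)\psi'(r)\,dr$. The integrand on the left is $\tau f-\de_\alpha f\,\tau\alpha$, and it is integrable because $u\in C^2(\overline\Omega)$. Since $\rho(1+|\alpha|)\leq C$, Lemma \ref{structure} gives $|f|+(1+|\alpha|)|\de_\alpha f|\leq C\Pi$. The claim now follows from Lemma \ref{char}.

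\begin{lemma}\label{energy}
For every $\lambda>0$ there is $C_\lambda$, independent of $\ep$ and $b$, such that $\int_\Omega\rho_\ep^\lambda\cE_\ep\leq C_\lambda$. In particular, for every $r>0$, the $L^2$ norm of $\na Du$ on $\{\rho\geq r\}$ is bounded independently of $\ep$ and $b$.
\end{lemma}
\begin{proof}
Since $\rho_\ep\leq C$, we may assume that $\lambda$ is small. Let $Y=\rho_\ep^\lambda\nu_\ep$ and $\mathcal V=\na_{Z_\ep}Y-(\dv Y)Z_\ep+(F_\ep+b)Y$. By \eqref{bochner} and the equation,
$$
\dv\mathcal V=\tr(\na Y\,\na Z_\ep)+K\rho_\ep W_\ep\dv\nu_\ep\dv Y+2\la J\na_TY,Z_\ep\ra+YF_\ep .
$$
The derivative of $Y$ with respect to $\na_Hu$ is symmetric. Its eigenvalues $\lambda_i$ lie between $\lambda\rho_\ep^{\lambda-1}$ and $\rho_\ep^{\lambda-1}$. If $v_i$ are orthonormal eigenvectors, \eqref{hess}, Lemma \ref{structure} and $W_\ep\omega^2\leq C\rho_\ep$ give
$$
\tr(\na Y\,\na Z_\ep)=\sum_i\lambda_i\big\la dZ_\ep(\na_{v_i}Du),\na_{v_i}Du-2\omega Jv_i\big\ra\geq\rho_\ep^\lambda\big(C^{-1}\lambda\,\cE_\ep-C\big).
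$$
Since $\dv Y=\rho_\ep^\lambda(\dv\nu_\ep+\lambda\,\nu_\ep\log\rho_\ep)$, the second term of $\dv\mathcal V$ is at least $-\frac K4\lambda^2\rho_\ep^\lambda\cE_\ep$. The last two terms are bounded in absolute value by $C\rho_\ep^\lambda\sqrt{\cE_\ep}$. For small $\lambda$ we conclude that $\dv\mathcal V\geq C^{-1}\lambda\rho_\ep^\lambda\cE_\ep-C/\lambda$.

With $\psi=\rho\rho_\ep^{\lambda-1}$, on $M\smallsetminus S_M$ we have
$$
\rho^{-1}\mathcal Vu=B_\ep\,\tau\psi-(\rho W_\ep+\alpha B_\ep)\psi H+(F_\ep+b)\psi .
$$
By \eqref{alphaint} and \eqref{bdry} the flux of $\mathcal V$ is bounded, and the estimate follows. The last statement follows from it and from \eqref{vertical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\int_MH^{-1}d\sigma_H$ is finite.

\noindent{\it Step I: a localized identity.} Let $\psi=\psi(\rho)$ be smooth, and zero for small $\rho$. Put
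$$
\cX_\psi=\psi\,(\cX+b\nu)+(Z\psi)\,\nu-(\nu\psi)\,Z .
$$
This field is continuous on $\overline\Omega$, and $\rho^{-1}\cX_\psi u=\psi(2\mu R-R^2H+b)+B\,\tau\psi$. Since $[\nu,Z]=\na_\nu Z-\na_Z\nu$, Lemma \ref{identity} gives
\begin{equation}\label{local}
\dv\cX_\psi=\psi\Big(N(N+2)+\cD+\frac{b\mu}R\Big)+\rho\psi'\,\Gamma-(\cL u-b)(\psi h+\nu\psi),
\end{equation}
where
$$
\Gamma=(\na_\nu Z+\mathcal Y)\log\rho,\qquad\mathcal Y=\cX-\na_Z\nu+HZ+(K\rho WH-F)\nu .
$$
We claim that
\begin{equation}\label{Gamma}
\Gamma\geq C^{-1}\cE-C(1+\cD),\qquad\cD\leq C(1+\cE).
\end{equation}
Let $\cE'=\cE-\rho^{-1}\|\na_\nu Du\|^2$. For $V\in\cH\cap\nu^\perp$, \eqref{metric} shows that
$$
\|\na_VDu\|^2\asymp\rho^2W\Big(|\na_V\nu|^2+(1+a^2)\big((V\log L)^2+(V\vt)^2\big)\Big).
$$
As $\rho W(1+a^2)R^{-2}=1/\Lambda$ is bounded, Lemma \ref{positive} and the expression of $\cQ$ give $1+\cE'\asymp1+\cD$. This proves the second inequality in \eqref{Gamma}. Next, $D\rho=\na_\nu Du-2\omega\eta$ by \eqref{hess}, so Lemma \ref{structure} gives
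$$
(\na_\nu Z)\log\rho\geq C^{-1}(\cE-\cE')-C .
$$
By \eqref{Fformula},
$$
\mathcal Y=\rho\Big(KWh+\frac{(\mu-5)W+\gamma}R\Big)\nu-\rho(E+2\alpha W)\eta-\frac\rho m(\gamma J\beta+J_0\Theta)+\rho(\mu G-e)T .
$$
We use $|G|+|e_0|+|a|W\leq Cc^{-1/3}$, \eqref{coeff} and Lemma \ref{positive}. They show that the horizontal part of $\mathcal Y$ has length at most $C\rho L^{-1}(1+\sqrt\cD)$, and the vertical part at most $CL\sqrt\rho$. Moreover $|\na_H\rho|\leq CL\sqrt\cE$ and $|T\rho|=|\nu\omega|\leq L^{-1}\sqrt{\rho\cE}$. Hence $|\mathcal Y\log\rho|\leq C(1+\sqrt\cD)\sqrt\cE$, and \eqref{Gamma} follows.

\noindent{\it Step II: the choice of the parameters.} Given a small $\lambda>0$, put
$$
b=|\log\lambda|^{-1},\qquad\rho_1=\exp(-\lambda^{-2/3}).
$$
Choose $0<\rho_0\leq\rho_1/2$ with $\rho_0^{\lambda/2}(1+C_{\lambda/2})\leq\lambda$. Let $\psi=\rho^\lambda\chi(\rho/\rho_0)$, where $\chi$ is a fixed smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$.

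As $\ep\to0$, the coefficients of $\cL_\ep$ converge to those of $\cL$ uniformly on $\{\rho\geq\rho_0,\ |Du|\leq C\}$. By Lemma \ref{energy} we can therefore fix $\ep\leq\rho_0$ such that
\begin{equation}\label{residual}
\int_{\{\rho\geq\rho_0\}}\Big(|\cL u-b|^2+|\cL u-b|\,|\psi h+\nu\psi|\Big)\leq\lambda .
\end{equation}
Now $u$ depends only on $\lambda$.

The function $\rho\psi'-\lambda\psi$ lies between $0$ and $C\rho^\lambda$, and it is supported in $\{\rho_0\leq\rho\leq2\rho_0\}$, where $\cE\asymp\cE_\ep$. By \eqref{Gamma}, Lemma \ref{energy} and the choice of $\rho_0$,
$$
\int_\Omega(\rho\psi'-\lambda\psi)\,\Gamma\geq-C\lambda .
$$
On $M$ we have $L(r,\alpha r)^2\leq Cr/\rho$ for $r\leq\rho$. So \eqref{bdry} gives $|\int_MB\,\tau\psi\,d\sigma_H|\leq C(\lambda+\rho_0^\lambda)\leq C\lambda$. Integrating \eqref{local}, for small $\lambda$ we obtain
\begin{equation}\label{master}
\int_\Omega\psi\Big(N(N+2)+\frac12\cD+\frac\lambda C\,\cE\Big)\leq\int_M\psi\,(2\mu R-R^2H)\,d\sigma_H+C(b+\lambda).
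\end{equation}
Note that $\psi\leq C^\lambda$ everywhere, and that $\psi\geq\exp(-\lambda^{1/3})$ on $\{\rho\geq\rho_1\}$. By \eqref{flux}, the inequality \eqref{HK} will follow once we show that $|\{\rho\leq\rho_1\}|\to0$ as $\lambda\to0$. We also record from \eqref{master} that $\int_{\{\rho\geq\rho_1\}}\cE\leq C/\lambda$.

\noindent{\it Step III: the set where $\rho$ is small.} Let $\zeta(\rho)\in[0,1]$ be equal to $1$ for $\rho\leq\rho_1$ and to $0$ for $\rho\geq\sqrt{\rho_1}$, with $|\rho\zeta'|\leq C\lambda^{2/3}$. The field $\zeta\omega J\na_Hu$ is tangent to $M$, and $\dv J\na_Hu=-N\omega$. Hence
\begin{equation}\label{omegasmall}
N\int_\Omega\zeta\omega^2\leq C\lambda^{2/3}\int_{\{\rho\geq\rho_1\}}\sqrt\cE+C\rho_1^{1/4}\int_\Omega\sqrt{\rho_\ep\cE_\ep}\leq C\lambda^{1/6}.
\end{equation}
Next let $\zeta_1(L_\ep)\in[0,1]$ be equal to $1$ for $L_\ep\leq b^8$ and to $0$ for $L_\ep\geq b^4$, with $|L_\ep\zeta_1'|\leq C/|\log b|$. By the equation, Lemma \ref{structure} and \eqref{vertical},
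$$
b\leq\dv Z_\ep+C\sqrt{\rho_\ep\cE_\ep},\qquad|Z_\ep|\leq CL_\ep^2,\qquad|Z_\ep\log L_\ep|\leq C\big(\sqrt{\rho_\ep\cE_\ep}+L_\ep+b\big).
$$
We multiply the first inequality by $\zeta_1$ and integrate by parts. On the support of $\zeta_1$ we have $\sqrt{\rho_\ep}\leq Cb^2\rho_\ep^{1/4}$. Lemma \ref{energy}, with exponent $\frac12$, then yields
$$
b\,|\{L_\ep\leq b^8\}|\leq Cb^2+\frac{Cb}{|\log b|}.
$$
If $\lambda$ is small, the conditions $\rho\leq\rho_1$ and $L_\ep\geq b^8$ force $|\omega|\geq b^8/C$. Together with \eqref{omegasmall} this gives
$$
|\{\rho\leq\rho_1\}|\leq\frac C{|\log b|}+C\lambda^{1/6}b^{-16}\longrightarrow0\qquad\text{as }\lambda\to0 .
$$
Letting $\lambda\to0$ in \eqref{master} we get $N(N+2)|\Omega|\leq\mu^2\int_MH^{-1}d\sigma_H$, which is \eqref{HK}.
\end{proof}

\subsection{The equality case}

\begin{proof}[Proof of Theorem \ref{rigid}]
Equality holds for $\Omega_{3/2}$ by \eqref{quotient}, and hence for its translates and dilates.

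Conversely, assume equality. Let $u_i$ be the solutions chosen above along a sequence $\lambda_i\to0$, and use the index $i$ for the corresponding quantities. By \eqref{master}, \eqref{flux} and \eqref{residual},
\begin{equation}\label{vanish}
\int_{\{\rho_i\geq r\}}\big(\cD_i+|\cL u_i|^2\big)\longrightarrow0\qquad\text{for every }r>0,
\end{equation}
and the boundary integral in \eqref{master} tends to $N(N+2)|\Omega|>0$. Since $R^2\leq C(L^2+L^3|\alpha|)$, \eqref{alphaint} shows that its integrand is bounded by $CL_i(1+\alpha^2)$. Therefore $\rho_i$ cannot tend to $0$ in measure on $M$ along any subsequence.

Passing to a subsequence, $u_i$ converges uniformly to a Lipschitz function $u\leq0$ which vanishes on $M$. Call a smooth function $\Phi$ on $\R^{N+1}$ \emph{admissible} if it vanishes wherever the horizontal part of its argument is sufficiently small. By Lemma \ref{energy}, $\Phi(Du_i)$ is bounded in $W^{1,2}(\Omega)$, so it is precompact in $L^2(\Omega)$ and in $L^2(M)$. The choice $\Phi=\chi(\rho/r)\na_Hu$, with $r$ arbitrary, shows that $\na_Hu_i\to\na_Hu$ in $L^2$. The choice $\Phi=\chi(\rho/r)\omega$ then shows that $\omega_i\to\omega$ in measure on $O=\{\rho>0\}$. Hence $\Phi(Du_i)\to\Phi(Du)$ weakly in $W^{1,2}$ for every admissible $\Phi$. By the convergence of the traces, $|O|>0$.

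In particular $\na Du$ is defined almost everywhere on $O$, and relations which are affine in $\na Du_i$, with coefficients depending continuously on $Du_i$, pass to the limit there. This applies to \eqref{hess}. By \eqref{vanish} and Lemma \ref{positive}, it also gives
$$
\mathring A=0,\qquad P=Q=0,\qquad\cL u=0\qquad\text{a.e. on }O .
$$
We now apply \eqref{trade} to $u_i$, with $\Theta=d\Phi$ and $\Phi$ an admissible function of $(\rho,\omega)$. By \eqref{vanish}, $J_0\,d\Phi$, $\kappa_i$ and $\beta_i$ tend to $0$ in $L^2$ on the support of $\Phi$. In the limit we get $\tau\Phi=R^{-1}\eta\Phi$. Thus
$$
\tau L=0,\qquad\tau\vt=\tfrac32R^{-2}\qquad\text{a.e. on }O .
$$

The function $U$ satisfies all these relations, and they determine $\na_VDu$ in terms of $Du$ for every $V$ orthogonal to $Du$. Let $\mathcal S(v)$ be the value of $\na DU$ at the point where $DU=v$. By Example \ref{model}, $\mathcal S$ is smooth on $\{v_H\neq0\}$. Almost everywhere on $O$, the matrix $\na Du-\mathcal S(Du)$ is symmetric by \eqref{hess}, and it vanishes on $Du^\perp$. So it is a multiple of $Du\otimes Du$. Since $\cL$ is elliptic and $\cL u=\cL U=0$, the multiple is zero:
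\begin{equation}\label{ode}
\na Du=\mathcal S(Du)\qquad\text{a.e. on }O .
\end{equation}

It follows that $\Phi(Du)$ is locally Lipschitz for every admissible $\Phi$. Hence $\rho$ has a continuous representative, $O$ is open, and $u$ is smooth on $O$. Fix a point of $O$, and choose $\xi_0$ so that $w=U(\xi_0^{-1}\circ\cdot)$ has the same gradient as $u$ at that point. Let $\Omega'$ be $\Omega$ minus the vertical line through $\xi_0$; this set is connected. Along any curve, \eqref{ode} is an ordinary differential equation for $Du$, and $Dw$ solves the same equation. So the set of points of $O\cap\Omega'$ where $Du=Dw$ is open. It is also closed in $\Omega'$, because $\rho$ is continuous and $\na_Hw\neq0$ on $\Omega'$.

Therefore $u=w-w_0$ in $\Omega$ for a constant $w_0>0$. This gives $\Omega\subset\{w<w_0\}$ and $M\subset\{w=w_0\}$. The set $\{w<w_0\}$ is connected, so it coincides with $\Omega$, and it is a translate of a dilate of $\Omega_{3/2}$.
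\end{proof}

As an application, a lower bound on the curvature bounds the ratio of perimeter to volume from below. The bound differs from the value of the Pansu ball by a factor which is $\frac{80}{81}$ for $n=2$ and tends to $1$ as $n\to\infty$.

\begin{corollary}\label{cor}
Let $\Omega$ be as in Theorem \ref{main}, and suppose that $H\geq H_0>0$ at every non-characteristic point. Let $\Omega^*$ be the Pansu ball with curvature $H_0$. Then
$$
\frac{\sigma_H(\de\Omega)}{|\Omega|}>\Big(1-\frac1{(4n+1)^2}\Big)\frac{\sigma_H(\de\Omega^*)}{|\Omega^*|}.
$$
\end{corollary}
\begin{proof}
By \eqref{quotient} with $q=1$, the right-hand side equals $\frac{16n(n+1)}{(4n+1)^2}H_0$. The inequality follows from \eqref{HK}. It is strict by Theorem \ref{rigid}, since the curvature of $\de\Omega_{3/2}$ is not constant.
\end{proof}

\end{document}
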